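\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Prescribed Gauss Curvature of Embeddings]{Prescribed Gauss Curvature of Embeddings\\ of Closed Surfaces into Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which smooth functions on a closed orientable surface are the Gauss curvature of a smooth embedding into $\R^3$. Such a function must be positive somewhere and, unless the surface is a sphere, negative somewhere. We show that there is no other condition. This extends Gluck's generalized Minkowski theorem from strictly positive functions on the $2$-sphere to all smooth functions and all genera. The embedding is obtained from an explicit model by local modifications along a system of arcs. Applications include surfaces with boundary and the realization of arbitrary sign patterns of the curvature.
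\end{abstract}

\maketitle

\section{Introduction}

For an immersion $f\colon W\to\R^3$ of a surface, let $K_f\colon W\to\R$ denote its Gauss curvature. Gluck's generalized Minkowski theorem of 1972 \cite{glu} says that every strictly positive function on $S^2$ is of the form $K_f$ for an embedding $f$. Shortly afterwards, Kazdan and Warner \cite{kw1,kw2} proved that a smooth function on a closed surface is the curvature of an abstract Riemannian metric whenever its signs are compatible with the Gauss--Bonnet formula. As Gluck's survey \cite{glu2} explains, the two theories meet in the case of positively curved spheres. The extrinsic problem remains in all other cases:
\begin{center}
\emph{Which functions on a closed surface are the curvature of an embedding into $\R^3$?}
\end{center}

For plane curves the corresponding statement is the converse of the four vertex theorem. Gluck proved it for positive curvature, and Dahlberg \cite{dah} removed the sign assumption; see \cite{dgpv}. For surfaces, dropping positivity leads to a Monge--Amp\`ere equation of mixed type, and we know of no earlier general existence theorem. Local solutions are known under hypotheses on the sign or the vanishing of the curvature, see e.g. \cite{lin1,lin2,hhl}. Global results outside the convex case concern mainly the sign of the curvature rather than its values; see \cite{gk} for hypersurfaces with boundary, and \cite{mmr} for the graphs of stable Gauss maps.

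In this paper we solve the problem for all smooth (that is, $C^\infty$) functions. By a \emph{realization} of a smooth function $K\colon W\to\R$ we mean a smooth embedding $f\colon W\to\R^3$ with $K_f=K$.

\begin{theorem}\label{main1}
Let $W$ be a closed connected orientable surface of genus $g$. For a smooth function $K\colon W\to\R$ the following are equivalent:
\begin{enumerate}[(i)]
\item $K$ has a realization.
\item $K$ is positive somewhere and, if $g\geq1$, also negative somewhere.
\end{enumerate}
\end{theorem}

Nothing is assumed about the zeros or the critical points of $K$. For instance, $K$ may equal $1$, $0$ and $-1$ on three subsurfaces of large genus, or change sign infinitely often near every point of a Cantor set. Closed non-orientable surfaces do not embed into $\R^3$, so the theorem covers all closed connected surfaces for which the question arises.

\begin{theorem}\label{main2}
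On a compact connected orientable surface with non-empty boundary, every smooth function has a realization.
\end{theorem}

The curvature is the Jacobian of the Gauss map, so prescribing $K$ includes prescribing the singular locus of a map between surfaces. Our starting point is Wrazidlo's treatment \cite{wra} of singular loci of generic maps into the plane, which builds on Levine's cusp elimination \cite{lev}. He starts from an arbitrary map and imposes the desired singular pattern by modifications in thin neighborhoods of arcs, which may run across the old singular locus. We apply this idea to all level sets of the Jacobian at once. The moves of \cite{wra} need not preserve the class of Gauss maps, so we replace them by a move that prescribes the curvature in thin bands along non-asymptotic arcs (\Cref{insertion}). The bands cut the surface into small cells, and all critical points of $K$ are placed inside the bands. As the bands shrink, we obtain approximate realizations. It then suffices to correct the error near the critical points of $K$, since elsewhere it can be absorbed by a reparametrization.

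Several further ideas are borrowed. Composing $K$ with a diffeomorphism is basic in \cite{glu,kw2}, and Dahlberg \cite{dah} confines unwanted values of the curvature of a curve to short arcs. Our model uses a corrugation as in convex integration \cite{gro}. The analysis uses Meyer's multipliers \cite{mey}, one-sided smoothing kernels as in \cite{ste,ryc}, an elementary case of Yomdin's quantitative Sard theorem \cite{yom}, and Moser's homotopy method \cite{mos}.

We construct the model in \Cref{models}, the local modifications in \Cref{moves}, and approximate realizations in \Cref{approximate}. \Cref{equations} contains two analytic lemmas and is independent of the preceding sections. \Cref{main1} is proved in \Cref{proof}, and \Cref{main2} is deduced in \Cref{applications}.

\subsection*{Notation}
The letters $c,C$ denote positive constants that may change from line to line. We write $\varphi=O(\eps^\infty)$ if $|\partial^\alpha\varphi|\leq C_{\alpha,m}\,\eps^m$ for all $\alpha$ and $m$. Here $\eps$ may be a parameter or a non-negative function. We fix a smooth function $\theta\colon\R\to[0,1]$ with support in $(-2,2)$ and $\theta=1$ on $[-1,1]$.

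\section{Creased Models}\label{models}

In this section and the next two, $W$ is as in \Cref{main1}, and $K$ is a non-constant function satisfying (ii).

Let $\Sigma\subset\R^3$ be a closed surface with inward unit normal $\nu$. For a function $u$ on $\Sigma$ we consider the normal graph $\mathrm{id}+u\nu$, which is always assumed to lie in a fixed tubular neighborhood of $\Sigma$. In local coordinates, its second fundamental form is a positive multiple of a form $S(j^2u)$, and its curvature is $F(j^2u)$, where
\[
S(j^2u)=D^2u+S_0(j^1u),\qquad F(j^2u)=a(j^1u)\det S(j^2u),
\]
with $S_0$ and $a>0$ smooth. A tangent line is \emph{positive} for a $2$-jet $j$ if $S(j)$ is positive on it. If $\vartheta\neq0$ is a covector and we add $r\vartheta^2$ to the second order part of $j$, then
\begin{equation}\label{affine}
F(j+r\vartheta^2)=F(j)+r\,\mathfrak m(j,\vartheta).
\end{equation}
Here $\mathfrak m(j,\vartheta)>0$ if $\ker\vartheta$ is positive for $j$. In that case $\ker\vartheta$ is also positive for $j+r\vartheta^2$, for every $r\in\R$.

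\begin{definition}
A function $u\in C^1(\Sigma)$ is \emph{creased} if finitely many disjoint circles, the \emph{creases}, cut $\Sigma$ into compact subsurfaces, the \emph{pieces}, such that the following holds on each piece, boundary included:
\begin{enumerate}[(i)]
\item $u$ is smooth, and $k=F(j^2u)$ has no critical points.
\item Every point has a positive line for $j^2u$, and the tangent lines of the creases are positive.
\end{enumerate}
An open interval $I$ is \emph{regular} if $W$ contains a coordinate rectangle $(0,1)\times I$ on which $K$ is the second coordinate.
\end{definition}

\begin{proposition}\label{model}
There are a surface $\Sigma\subset\R^3$ diffeomorphic to $W$, a creased function $u$ on $\Sigma$, and at most three disjoint regular intervals such that $k$ maps each piece into one of these intervals.
\end{proposition}

\begin{proof}
Attach $g$ thin handles to the open upper hemisphere of the unit sphere. Each handle consists of two surfaces of revolution about radial lines, whose profiles are graphs over these lines, and of a round tube about an arc joining them. In the resulting smooth surface $\Sigma$, each handle is an annulus $S^1\times[0,1]$ with coordinates $(x,y)$ such that $\partial_x$ is positive for $u=0$.

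By Sard's theorem, almost every number between $\min K$ and $\max K$ lies in a regular interval. If $g\geq1$, choose such numbers $a_-<0<a_+$. Rescale $\Sigma$ so that the curvature $a_0$ of its spherical part is also such a number and, if $g\geq1$, the curvature of $\Sigma$ lies in $(a_-,a_+)$ everywhere. Choose disjoint regular intervals $I_0\ni a_0$ and $I_\pm\ni a_\pm$.

On the unit sphere, $v=X_1X_3/(1+|X_3|)$ is a $C^1$ function that is smooth on both closed hemispheres. The stereographic coordinate $X_1/(1+|X_3|)$ is harmonic on each hemisphere, and $(\Delta+2)X_1=0$. Hence
\[
(\Delta+2)v=\mp\frac{2X_1}{1+|X_3|}\qquad\text{for }\pm X_3\geq0,
\]
and this function has no critical points. Transfer $v$ to the spherical part of $\Sigma$ and extend it smoothly over the handles. On the unit sphere, $\Delta+2$ is the linearization of $F$. So for small $\eps>0$, the function $k_*=F(j^2(\eps v))$ has values in $I_0$ and no critical points on the two halves of the spherical part. This finishes the case $g=0$.

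For $g\geq1$ we may also assume that $a_-+\eps<k_*<a_+$, that $[a_\pm,a_\pm+\eps]\subset I_\pm$, and that $\mathfrak m=\mathfrak m(j^2(\eps v),dy)>0$ on the handles. On a handle, define $\lambda(x,y)\in(0,1)$ by $\lambda a_++(1-\lambda)a_-+\eps/2=k_*$, and put
\[
\kappa(x,y,t)=\begin{cases}a_++\eps t,&0\leq t<\lambda(x,y),\\ a_-+\eps t,&\lambda(x,y)<t\leq1.\end{cases}
\]
Solve $U_{tt}=(\kappa-k_*)/\mathfrak m$ with $U=U_t=0$ at $t=0$. By the choice of $\lambda$ we have $U_t=0$ at $t=1$. Extend $U$ and $\kappa$ to even $2$-periodic functions of $t$; then $U$ is $C^1$. For a large even integer $n$, let
\[
u=\eps v+n^{-2}U(x,y,ny)
\]
on the handles, and $u=\eps v$ elsewhere. This is a $C^1$ function. Its creases are the equator and the curves $ny\in\mathbb Z$ and $ny\in2\mathbb Z\pm\lambda(x,y)$, which are disjoint circles of slope $O(1/n)$.

On each piece of a handle, $j^2u=j^2(\eps v)+U_{tt}\,dy^2+n^{-1}R$, where $R$ is a smooth function of $(x,y,t,1/n)$ evaluated at $t=ny$. So lines of slope $O(1/n)$ are positive. By \eqref{affine}, $k=\kappa+O(1/n)$ and $|\partial_yk|=n\eps+O(1)$. The claim follows for large $n$.
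\end{proof}

\section{Local Modifications}\label{moves}

Fix $\Sigma$ and $u$ as in \Cref{model}, and coordinates $(x,y)$ near the creases in which they are given by $y=0$. A \emph{box} is an open coordinate rectangle $B$ with the following two properties. First, either $\overline B$ misses the creases, or $B$ is centered on a crease and is a rectangle in the crease coordinates. Second, for each piece $\Omega$ meeting $B$, the derivative of $k$ along some constant vector field has a positive lower bound on $B\cap\Omega$. We only use boxes so small that no two of them cover $\Sigma$. Let $B'$ be the concentric rectangle of half the size.

Every point is the center of a box $B$ and of a parallelogram $Q\subset B'$ whose sides, slightly prolonged, have positive tangent lines. For a point on a crease we take sides of slopes $\pm c$, where all slopes in $[-2c,2c]$ are positive near $Q$ for both adjacent pieces. Choose finitely many pairs $(B,Q)$ such that the interiors of the $Q$ cover $\Sigma$. Let $\gamma_1,\dots,\gamma_l$ be the creases, followed by the prolonged sides. After a small perturbation of the sides, these curves meet only in transverse double points that are not end points. We keep the name $Q$ for the perturbed quadrilaterals.

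\begin{proposition}[Collapsing bands]\label{collapse}
There are a foliation by curves of a neighborhood of $\bigcup\gamma_j$ and a smooth family of maps $\pi_\delta\colon\Sigma\to\Sigma$, $0\leq\delta\leq1$, with the following properties. Let $N$ be the singular locus of $\pi_0$.
\begin{enumerate}[(a)]
\item $\pi_\delta$ is the identity outside a compact subset of the foliated neighborhood. This subset is covered by finitely many \emph{standard charts}, with leaves $x=\mathrm{const}$, in which
\[
\pi_\delta(x,s)=(x,\psi_\delta(x,s)),\qquad\psi_\delta=(1-\delta)\psi+\delta s .
\]
The displacement $|\psi-s|$ is small compared with the charts. The function $\mu=\partial_s\psi$ is non-negative and vanishes to infinite order at its zeros.
\item $\tau=\pi_0(N)$ is a finite union of compact curves transverse to the leaves. For $z\in N$, the line $\ell_z=d\pi_0(T_z\Sigma)$ is positive for $j^2u$ (for both one-sided jets if $\pi_0(z)$ is on a crease).
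\item For some $\eta>0$ we have $\pi_\delta(x,s)=(x,\delta s)$ for $|s|\leq2\eta$ in the crease coordinates. The band $\Gamma=\{|s|\leq\eta\}$ misses the chosen boxes that are not centered on a crease.
\item $\partial Q\subset\Int N$ and $\pi_\delta(B')\subset B$ for each chosen pair $(B,Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a double point, the two tangent lines divide the projective line into two closed arcs. One of them consists of positive lines. Away from the creases this holds because the positive lines of a quadratic form are a connected set, and on the creases it holds by the choice of slopes.

Choose a line field near $\bigcup\gamma_j$ that is transverse to all $\gamma_j$, avoids this positive arc at each double point, and is spanned by $\partial_y$ near the creases. This is possible because the lines transverse to a given line form an affine space. Choose a metric for which $\partial_y$ has unit length near the creases. The standard chart of $\gamma_j$ consists of a parameter $x$ on a slight prolongation of $\gamma_j$ and the signed length along the leaves.

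Given $\eps>0$, choose $b\in C_c^\infty(\R)$ with $b(t)=t$ for $|t|\leq1$ and $-\eps\leq b'(t)<1$ for $|t|>1$. Let $\alpha_j(x)\in[0,1]$ be a cutoff function that equals $1$ exactly on $\gamma_j$. In the chart of $\gamma_j$ put
\[
\phi_j(x,s)=\bigl(x,\ s-\alpha_j(x)\,\eta_j\,b(s/\eta_j)\bigr),
\]
and extend $\phi_j$ by the identity. Its derivative along the leaves lies in $[0,1+\eps]$. This derivative vanishes exactly on the band $N_j=\gamma_j\times[-\eta_j,\eta_j]$, hence to infinite order there, and $\phi_j$ collapses $N_j$ onto $\gamma_j$. Take $1\gg\eta_1\gg\dots\gg\eta_l$ and $\pi_0=\phi_1\circ\dots\circ\phi_l$. Let $\pi_\delta$ move each point along its leaf by $1-\delta$ times its displacement under $\pi_0$.

Then (a) follows from the chain rule, and $z\in N$ if and only if $\phi_{j+1}\cdots\phi_l(z)\in N_j$ for some $j$. Since $\phi_{j+1}\cdots\phi_l$ moves points by much less than $\eta_j$, the set $N$ contains $\gamma_j\times[-\eta_j/2,\eta_j/2]$. This gives (d), and also (c) because the creases come first in the list.

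The set $\tau$ is the union of the curves $\phi_1\cdots\phi_{j-1}(\gamma_j)$, and each $\ell_z$ is tangent to one of them. Such a curve differs from $\gamma_j$ only near its double points with curves $\gamma_i$, $i<j$, where it equals $\phi_i(\gamma_j)$. In the chart of $\gamma_i$, the map $\phi_i$ multiplies the slope of $\gamma_j$ by a factor in $[0,1+\eps]$. By the choice of the line field, the resulting lines are positive if $\eps$ and the $\eta_i$ are small. This proves (b).
\end{proof}

We write $(x,s)$ for standard coordinates in the source of $\pi_\delta$, and $(x,y)$ in the target. Put $\mu_\delta=\partial_s\psi_\delta\geq\delta$. For $\delta>0$ the map $\pi_\delta$ is a local diffeomorphism of degree one, hence a diffeomorphism. Each derivative of $\pi_\delta^{-1}$ is bounded by a power of $1/\delta$.

\begin{definition}
A family $v=(v_\delta)$ of smooth functions on $\Sigma$, defined for small $\delta>0$, is \emph{admissible} if $(\delta,z)\mapsto j^2v_\delta(\pi_\delta(z))$ extends smoothly to $\delta=0$. The value at $\delta=0$ is denoted by $Jv(z)$. The family is \emph{positive} if $\ell_z$ is positive for $Jv(z)$ for all $z\in N$.
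\end{definition}

\begin{proposition}[Smoothing creases]\label{smoothing}
There is a positive admissible family $u^0$ with $u^0_\delta=u$ on $\pi_\delta(\Sigma\setminus\Gamma)$.
\end{proposition}

\begin{proof}
Near a crease, let $u^\pm$ be smooth extensions of $u|_{\{\pm y\geq0\}}$. Since $u$ is $C^1$, we have $u^+-u^-=y^2e(x,y)$ with $e$ smooth. Choose a smooth function $\beta$ with $\beta=0$ on $(-\infty,-\eta]$ and $\beta=1$ on $[\eta,\infty)$. Put $u^0_\delta=u^-+\beta(y/\delta)y^2e$ near the crease, and $u^0_\delta=u$ elsewhere. At $y=\delta s$, the $2$-jet of this function is smooth in $(\delta,x,s)$, with limit
\[
j^2u^-(x,0)+(s^2\beta(s))''e(x,0)\,dy^2 .
\]
The claim follows from \Cref{collapse}(b),(c).
\end{proof}

Let $DF_j$ denote the derivative of $F$ at $j$ along the fiber of the $2$-jet bundle.

\begin{proposition}[Inserting curvature]\label{insertion}
Let $\bar u$ be a positive admissible family, and let $G\in C^\infty(\Sigma)$. There is an admissible family $v$ with the following properties.
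\begin{enumerate}[(a)]
\item $\partial_s\bigl(DF_{J\bar u}(Jv)-G\bigr)=0$ at each point of $N$ where $\partial_sJ\bar u=0$.
\item Suppose that $\supp G\subset N$. Then $Jv=0$ outside $N$, and for $z\in N$ we have $Jv(z)=r\vartheta^2$, where $\ker\vartheta=\ell_z$ and $r\,\mathfrak m(J\bar u(z),\vartheta)=G(z)$. In particular, $\bar u+v$ is positive, $F(J\bar u+Jv)=F(J\bar u)+G$, and $DF_{J\bar u}(Jv)=G$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \Cref{collapse}(b), each point of $\tau$ has a neighborhood $V=I\times(y_0-d,y_0+d)$ in a standard chart such that $\tau$ misses $\overline I\times[y_0+d,y_0+2d]$. Let $r$ be a smooth function with compact support in $\pi_0^{-1}(V)$. For small $\delta>0$ put
\[
v_\delta(x,y)=\zeta(y)\int_{y_0-d}^y(y-y')\,r(\pi_\delta^{-1}(x,y'))\,dy',
\]
where $\zeta=1$ near $(-\infty,y_0+d]$ and $\zeta=0$ near $[y_0+2d,\infty)$. Extend $v_\delta$ by zero.

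Let $q=\int r\mu_\delta\,ds$ and $\hat v=\int q\mu_\delta\,ds$, both integrated from the bottom of the chart, and let $\vartheta_\delta=dy-\partial_x\psi_\delta\,dx$. Omitting the factor $\zeta$, we have at the point $\pi_\delta(x,s)$
\begin{gather*}
v_\delta=\hat v,\qquad dv_\delta=\hat v_x\,dx+q\,\vartheta_\delta,\\
D^2v_\delta=(\hat v_{xx}-q\,\partial_x^2\psi_\delta)\,dx^2+2q_x\,dx\,\vartheta_\delta+r\,\vartheta_\delta^2 .
\end{gather*}
Thus $v$ is admissible. Now let $\delta=0$. Since $\mu$ vanishes to infinite order on $N$, so do $q_s$ and $\hat v_s$. The cutoff takes place away from $\tau$, so $\partial_sJv=r_s\vartheta_0^2$ on $N$, where $\ker\vartheta_0=\ell_z$. If $\supp r\subset N$, then $r\mu=0$, hence $q=\hat v=0$ and $Jv=r\vartheta_0^2$.

Choose finitely many functions $\chi_i$, supported in such neighborhoods $V_i$, with $\sum\chi_i=1$ near $\tau$. Apply the construction to $r_i=(\chi_i\circ\pi_0)\,G/\mathfrak m_i$, where $\mathfrak m_i$ is a positive function that equals $\mathfrak m(J\bar u,\vartheta_0)$ near $N$, and add the results. Part (b) follows from \eqref{affine}. At a point as in (a), the functions $\chi_i\circ\pi_0$ and $\mathfrak m_i$ have zero $s$-derivative. Hence $\partial_sDF_{J\bar u}(Jv)=\sum\mathfrak m_i\,\partial_sr_i=G_s$ there.
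\end{proof}

\section{Approximate Realizations}\label{approximate}

Let $Z\subset W$ be the set of critical points of $K$.

\begin{proposition}\label{approx}
After a suitable identification of $W$ with $\Sigma$, there are a positive admissible family $\bar u$ and an open set $\mathcal O$ with $Z\subset\mathcal O\subset\Int N$ such that $F(J\bar u)=K$ on $W$, and
\[
F(j^2\bar u_\delta)\circ\pi_\delta-K=O(\delta^\infty)\quad\text{on }\mathcal O .
\]
\end{proposition}

\begin{proof}
$(1)$. We first make the limit curvature regular outside $\Gamma$. For a piece $\Omega$ put $\Omega'=\Omega\setminus\Int\Gamma$. These sets are disjoint, and $\pi_\eps(\Omega')=\Omega\setminus\{|y|<\eps\eta\}$ for $\eps>0$. Choose $G\in C^\infty(\Sigma)$ equal to $\partial_\eps(k\circ\pi_\eps)|_{\eps=0}$ on each $\Omega'$. Apply \Cref{insertion} to $u^0$ and $G$, and put $\widetilde K_\eps=F(Ju^0+\eps Jv)$. On $\Omega'$ we have $Ju^0=j^2u\circ\pi_0$, so $\partial_sJu^0=0$ on $N\cap\Omega'$. Hence
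\[
\widetilde K_\eps-k\circ\pi_\eps=\eps e+O(\eps^2)\quad\text{in }C^1(\Omega'),
\]
where $e=DF_{Ju^0}(Jv)-G$ satisfies $e_s=0$ on $N\cap\Omega'$.

In a standard chart, the gradient of $\widetilde K_\eps\circ\pi_\eps^{-1}-k$ is therefore bounded by
\[
C\eps+C\,\frac{\eps|e_s|+\eps^2}{(1-\eps)\mu+\eps}.
\]
This tends to zero uniformly. Indeed, given $\lambda>0$, the fraction is at most $\lambda+\eps$ where $|e_s|\leq\lambda$, while $\mu$ has a positive lower bound where $|e_s|\geq\lambda$. Outside the standard charts, $\pi_\eps$ is the identity. Thus $\widetilde K_\eps\circ\pi_\eps^{-1}-k$ tends to zero in $C^1(\pi_\eps(\Omega'))$.

Fix a small $\eps$ and write $\widetilde K=\widetilde K_\eps$. Then $u^0+\eps v$ is positive. On each convex set $B\cap\pi_\eps(\Omega')$, the function $\widetilde K\circ\pi_\eps^{-1}$ has values in one of the regular intervals $I$ of \Cref{model}, and has positive derivative along a constant vector field. Let $\xi$ be a non-zero linear function that is constant along this field. Then $(\xi,\widetilde K\circ\pi_\eps^{-1})$ embeds $B\cap\pi_\eps(\Omega')$ into $\R\times I$.

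$(2)$. Next we identify $W$ with $\Sigma$. The compact set $T=\Sigma\setminus\Int N$ misses $\Gamma$ and all $\partial Q$. Choose a compact smooth subsurface with the same property that contains $T$ in its interior. Each of its components lies in some $Q$, and hence in a component of $B'\setminus\Gamma$, which is an open rectangle. Fill in its holes inside this rectangle. The resulting discs have disjoint boundaries, and no two of them cover $\Sigma$, so any two are nested or disjoint. The maximal ones are disjoint closed discs $D_i$ whose interiors cover $T$.

By part $(1)$ and \Cref{collapse}(d), each $D_i$ has an embedding into some $\R\times I$ with second component $\widetilde K$. After affine changes of the first components, these embeddings become orientation preserving embeddings with disjoint images in the rectangles $(0,1)\times I\subset W$. By the disc theorem \cite{pal} they extend to a diffeomorphism $\Sigma\to W$, which we use as the identification. Then $K=\widetilde K$ and $dK\neq0$ on $\bigcup D_i$. So $Z$ and $\supp(K-\widetilde K)$ lie in $\Int N$. Applying \Cref{insertion}(b) to $u^0+\eps v$ and $G=K-\widetilde K$, we get a positive admissible family $\bar u$ with $F(J\bar u)=K$.

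$(3)$. Choose an open set $\mathcal O\supset Z$ with closure in $\Int N$. The error $F(j^2\bar u_\delta)\circ\pi_\delta-K$ is smooth in $(\delta,z)$ and vanishes at $\delta=0$. Suppose that its Taylor series in $\delta$ begins with $\delta^iG_i$ on $\mathcal O$, where $i\geq1$. Cut off $G_i$ outside $\mathcal O$ so that its support lies in $N$, and let $v^i$ be given by \Cref{insertion}(b). Subtracting $\delta^iv^i_\delta$ from $\bar u_\delta$ removes this term on $\mathcal O$ and does not change $J\bar u$. This defines $v^1,v^2,\dots$ inductively. As in Borel's lemma, $\bar u_\delta-\sum_i\theta(\delta/\delta_i)\,\delta^iv^i_\delta$ is admissible and has the required Taylor series if $\delta_i\to0$ fast enough.
\end{proof}

\section{Two Model Equations}\label{equations}

On a strip $\R\times[t_0,t_1]$ with coordinates $(P,t)$ we consider the operator
\begin{equation}\label{operator}
\mathcal M(\Phi)=\Phi_{tt}+\kappa\,A_1(\Phi_t)\,(\Phi_{PP}-2b\,\Phi_{Pt})-A_2(\Phi_t)\,\Phi_t-A_3(\Phi_t)\,H .
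\end{equation}
The functions $b(P)$ and $A_i(\Psi)=A_i(P,t,\Psi)$, $|\Psi|\leq2$, are bounded with all derivatives, and $A_1\geq c$. The source $H(P,t)$ is $O(\eps^\infty)$ and is supported in $I\times[t_*,t_1]$, where $t_*>t_0$ and $I$ is a compact interval of length between $1$ and $C/\eps$. All constants below, including the required smallness of $\eps$, depend only on the constants in the hypotheses.

The first lemma makes no assumption on the sign or the zeros of $\kappa(P,t)$. It solves the equation to infinite order at the degenerate zeros.

\begin{lemma}\label{degenerate}
Suppose that $\kappa$ is bounded with all derivatives. For small $\eps$ there is a smooth function $\Phi=O(\eps^\infty)$, supported in $I\times[t_*,t_1]$, such that
\[
\mathcal M(\Phi)=O\bigl((\eps(|\kappa|+|\kappa_P|))^\infty\bigr).
\]
\end{lemma}

\begin{proof}
There is a Schwartz function $\varrho$ supported in $[1,\infty)$ whose integral is $1$ and whose higher moments all vanish. A continuous rapidly decreasing function on $[1,\infty)$ with these moments is given in \cite[Ch.~VI, \S3.2]{ste}, and multiplicative convolution with a bump function makes it smooth.

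Let $\lambda(P)$ have bounded derivatives, and equal $0$ to the left of $I$ and $1$ to the right of $I$. Put
\[
\Pi_j\varphi(P)=\int\varrho(r)\bigl[\lambda(P)\,\varphi(P+2^{-j}r)+(1-\lambda(P))\,\varphi(P-2^{-j}r)\bigr]\,dr,
\]
and let $\Delta_0=\Pi_0$ and $\Delta_j=\Pi_j-\Pi_{j-1}$. These operators preserve the property of being supported in $I$, and $\sum_j\Delta_j$ is the identity. Let $\|\cdot\|_\sigma$ be the H\"older norm in $P$ of non-integer order $\sigma>0$. Taylor's formula and the vanishing moments give
\begin{equation}\label{LP}
|\partial_P^i\Delta_j\varphi|\leq C_{i,\sigma}\,2^{j(i-\sigma)}\|\varphi\|_\sigma\qquad(i,j\geq0).
\end{equation}
Conversely, if $|\partial_P^i\varphi_j|\leq2^{j(i-\sigma)}$ for $0\leq i\leq\lceil\sigma\rceil$, then $\|\sum\varphi_j\|_\sigma\leq C_\sigma$. To estimate the difference at two points $P,P'$, one splits the sum at $2^{-j}\approx|P-P'|$.

Put $\theta_j=\theta(4^j\kappa)\,\theta(2^j\kappa_P)$. On $\supp\theta_j$, the $i$-th $P$-derivatives of $4^j\kappa$ and of $2^j\kappa_P$ are $O(2^{ij})$ for all $i\geq0$. Hence $|\partial_P^i(4^j\kappa\theta_j)|\leq C_i2^{ij}$. It follows that the truncated operator
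\[
\mathcal T(\Phi,\Psi)=\sum_j\kappa\,\theta_j\,(\partial_P^2\Delta_j\Phi-2b\,\partial_P\Delta_j\Psi)
\]
loses no derivatives: $\|\mathcal T(\Phi,\Psi)\|_\sigma\leq C_\sigma\|(\Phi,\Psi)\|_\sigma$, uniformly in $t$. Consider the system
\begin{equation}\label{ODE}
\Phi_t=\Psi,\qquad\Psi_t=-A_1(\Psi)\,\mathcal T(\Phi,\Psi)+A_2(\Psi)\,\Psi+A_3(\Psi)\,H,
\end{equation}
with zero data at $t_0$. On the ball $\|(\Phi,\Psi)\|_{1/2}\leq1$, its right-hand side is Lipschitz for $\|\cdot\|_{1/2}$. On the same ball $\mathcal T(\Phi,\Psi)$ is uniformly bounded. So the product and composition inequalities for H\"older norms bound the $\|\cdot\|_\sigma$-norm of the right-hand side by $C_\sigma(\|(\Phi,\Psi)\|_\sigma+\|H\|_\sigma)$, for every $\sigma$.

Thus for small $\eps$ the Picard iterates starting at $0$ stay in this ball, converge on $[t_0,t_1]$, and satisfy $\|(\Phi,\Psi)\|_\sigma\leq C_\sigma\sup_t\|H\|_\sigma$ for all $\sigma$. They are supported in $I\times[t_*,t_1]$. The limit inherits these properties. Every derivative of $\theta_j$ in $(P,t)$ is bounded by a power of $2^j$. Using \eqref{LP} with large $\sigma$, we can therefore differentiate \eqref{ODE} repeatedly in $t$. This shows that $\Phi$ is smooth and $O(\eps^\infty)$.

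Finally,
\[
\mathcal M(\Phi)=A_1\,\kappa\sum_j(1-\theta_j)(\partial_P^2\Delta_j\Phi-2b\,\partial_P\Delta_j\Psi).
\]
By \eqref{LP}, the $j$-th term is $O((\eps2^{-j})^\infty)$. It vanishes near any point where $|\kappa|+|\kappa_P|<4^{-j}$. Summing over the remaining $j$ proves the claim.
\end{proof}

The second lemma gives exact solutions when $\kappa$ is negative, possibly small, and slowly varying.

\begin{lemma}\label{hyperbolic}
Let $1\leq n\leq1/\eps$. Suppose that
\[
c/n\leq-\kappa\leq C/n,\qquad|d\kappa|\leq C/n,\qquad|\partial^\alpha\kappa|\leq C_\alpha n^{2|\alpha|}.
\]
For small $\eps$ there is a smooth solution $\Phi=O(\eps^\infty)$ of $\mathcal M(\Phi)=0$ that vanishes for $t\leq t_*$ and for $\operatorname{dist}(P,I)\geq C$.
\end{lemma}

\begin{proof}
Put $a=-n\kappa A_1\in[c,C]$ and $\lambda=n^{-5}$. In the variables $P'=P/\lambda$ and $t'=t/\lambda$, the equation for $U=(U_1,U_2)=(n^{-1/2}\Phi_P,\Phi_t)$ is
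\[
U_{t'}=M\,U_{P'}+\lambda\begin{pmatrix}0\\A_2U_2+A_3H\end{pmatrix},\qquad M=\begin{pmatrix}0&n^{-1/2}\\ n^{-1/2}a&-2ab/n\end{pmatrix}.
\]
This system is symmetrized by $\operatorname{diag}(a,1)$. The derivatives of $a$ of order $i\geq1$ in $(P,t)$ are $O(n^{5(i-1)})$. So all derivatives of $a$ and $M$ in $(P',t',U)$ are bounded, and those involving $P'$ or $t'$ are $O(\lambda)$.

We use the standard theory of symmetrizable systems \cite[Ch.~16]{tay}. The smooth solution with zero initial data exists as long as $\|U\|_{C^1}\leq1$, and it propagates with bounded speed. Let $e_i$ be its $H^i$-norm in $P'$, weighted by the symmetrizer. The commutator estimates give
\[
\frac{de_i}{dt'}\leq C_i\,(\lambda+\|U\|_{C^1})\,e_i+C_i\,\lambda\,\|H\|_{H^i}.
\]
The time interval has length $O(1/\lambda)$. As long as $\|U\|_{C^1}\leq\lambda$, Gronwall's inequality therefore gives $e_i\leq C_i\sup\|H\|_{H^i}\leq C_{i,m}\eps^m$ for all $i,m$. Since $\lambda\geq\eps^5$, the case $i=2$ gives $\|U\|_{C^1}\leq\lambda/2$ for small $\eps$. So the solution exists, and these estimates hold, on the whole strip. Time derivatives are estimated by means of the equation. Now take $\Phi=\int_{t_0}^tU_2\,dt$.
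\end{proof}

\section{Proof of \Cref{main1}}\label{proof}

$(i)\Rightarrow(ii)$. The curvature is positive at a point farthest from the origin. If $g\geq1$, the total curvature is at most $0$, so $K$ is also negative somewhere.

$(ii)\Rightarrow(i)$. If $K$ is constant, then $g=0$, and we take a round sphere. Otherwise let $\bar u$ and $\mathcal O$ be as in \Cref{approx}, and regard $\pi_\delta$ as a map $W\to\Sigma$. Fix a metric on $W$, put
\[
\rho=|K|+|dK|,
\]
and choose $c_*>0$ such that $Y=\{|dK|\leq c_*\}\subset\mathcal O$. From now on $\delta$ runs through the reciprocals of large integers.

We consider families of maps
\begin{equation}\label{family}
f=(\mathrm{id}+\bar u_\delta\nu)\circ\pi_\delta+O(\delta^\infty)\colon W\to\R^3,
\end{equation}
and their errors $E=K_f-K$. For small $\delta$ these maps are embeddings, because the projection of $f\circ\pi_\delta^{-1}$ to $\Sigma$ is $C^1$-close to the identity. The derivatives of $\pi_\delta^{-1}$ grow polynomially in $1/\delta$. So a change of $f$ by $O(\delta^\infty)$, or by $O((\delta\rho)^\infty)$, changes $E$ by a term of the same kind. In particular, we always have $E\to0$ in $C^\infty(W)$ and $E=O(\delta^\infty)$ on $\mathcal O$. We will modify $f$ finitely many times within the class \eqref{family} to achieve
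\begin{equation}\label{goal}
E=O\bigl((\delta|dK|)^\infty\bigr)\quad\text{on }\mathcal O .
\end{equation}

\subsection{Legendre rectangles}\label{legendre}

Let $z\in Y$. Choose a compact leaf segment $L\subset\mathcal O$ that contains $z$ in its interior and whose upper end is not in $Y$. This is possible because the leaf leaves $N$ within a standard chart. Near $L$ we have $\mu_\delta=\delta$.

First let $f=(\mathrm{id}+\bar u_\delta\nu)\circ\pi_\delta$. Near $L$, the map $f$ and its tangent plane are smooth in $(\delta,x,s)$ up to $\delta=0$, and their $s$-derivatives are divisible by $\delta$. The vectors $f_x$ and $f_s/\delta$ remain independent at $\delta=0$. Choose Euclidean coordinates $(X_1,X_2,X_3)$ such that at $z$, for $\delta=0$, the tangent plane is horizontal and $f_x$ points along the $X_1$-axis. Define the slopes $p,q$ by $dX_3=p\,dX_1+q\,dX_2$.

At $\delta=0$, the functions $p$ and $X_2$ depend only on $x$, and $p_x(z)\neq0$ because $\ell_z$ is positive. So $X_2=h(p)$ at $\delta=0$, where $h$ is smooth and $h'(0)=0$. The function
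\[
t=(X_2-h(p))/\delta
\]
is smooth up to $\delta=0$, and there $t_s\neq0$ along $L$. We orient the $X_2$-axis so that $t_s>0$. Thus $(p,t)$ are coordinates near $L$, and the change of coordinates and its inverse have derivatives bounded uniformly in $\delta$. With the same axes and the same $h$, this remains true for every family \eqref{family}.

Fix a narrow rectangle $[p_0,p_1]\times[t_0,t_1]$ corresponding to a neighborhood $R\subset\mathcal O$ of $z$ whose top side stays away from $Y$ as $\delta\to0$. Fix a cutoff function $\chi$ that equals $1$ near $z$ and whose support stays inside $R$, away from $\partial R$.

On $R$ we use the partial Legendre transform $w=pX_1-X_3$, viewed as a function of $p$ and $y=X_2$. Since $dw=X_1\,dp-q\,dy$,
\begin{equation}\label{leg}
f=(w_p,\ y,\ pw_p-w),\qquad K_f=-\frac{w_{yy}}{w_{pp}\,(1+p^2+w_y^2)^2}.
\end{equation}
Here $1/w_{pp}$ is the second derivative of the height $X_3$ in the direction $X_1$. Since $\bar u$ is admissible and positive, both $w_{pp}$ and $1/w_{pp}$ are bounded with all $(p,t)$-derivatives if $R$ is narrow.

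We replace $w$ by $w+\varphi$, where $\varphi=\delta^2\Phi(P,t)$ and $P=p/\delta$. That is, we add $(\varphi_p,0,p\varphi_p-\varphi)$ to $f$. Then
\[
\varphi_y=\delta\Phi_t,\qquad\varphi_{yy}=\Phi_{tt},\qquad\varphi_{pp}=\Phi_{PP}-2h'\Phi_{Pt}+h'^2\Phi_{tt}-\delta h''\Phi_t .
\]
Let $K'$ be the new curvature, and put
\[
\kappa=K+(1-\chi)E,\qquad H=\chi E,\qquad\Lambda=(1+p^2+(w_y+\delta\Phi_t)^2)^2 .
\]
Let $\Lambda_0$ be the value of $\Lambda$ for $\Phi_t=0$. By \eqref{leg} we have $w_{yy}=-(\kappa+H)\Lambda_0w_{pp}$, and hence
\begin{align*}
\Lambda\,(w_{pp}+\varphi_{pp})(\kappa-K')={}&(1+\kappa\Lambda h'^2)\,\Phi_{tt}+\kappa\Lambda\,(\Phi_{PP}-2h'\Phi_{Pt})\\
&+\kappa\bigl[(\Lambda-\Lambda_0)w_{pp}-\delta h''\Lambda\Phi_t\bigr]-\Lambda_0w_{pp}H .
\end{align*}
For narrow $R$ we have $1+\kappa\Lambda h'^2\geq1/2$. Dividing the right-hand side by this factor gives an operator \eqref{operator} with $b=h'$. Consequently, if $\Phi=O(\delta^\infty)$, the new error is
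\begin{equation}\label{newerror}
K'-K=(1-\chi)E+A\cdot\mathcal M(\Phi),
\end{equation}
where $A$ is bounded with all derivatives.

To apply \Cref{equations}, we extend the coefficients to all $p\in\R$. We do this by composing them with a fixed smooth map $\R\to[p_0,p_1]$ that is constant near $\pm\infty$ and is the identity on an interval containing the projection of $\supp\chi$ in its interior. The solutions given by \Cref{degenerate,hyperbolic} are supported over this interval for small $\delta$, and they vanish near the bottom of $R$. We always cut them off near the top of $R$, away from $Y$. The modification then extends by zero to $W$, and \eqref{newerror} holds near $Y\cap R$.

Fix finitely many such pairs $(R_i,\chi_i)$ so that the open sets $\Int\{\chi_i=1\}$ cover $Y$.

\subsection{Degenerate zeros}

For $i=1,2,\dots$ in turn, modify $f$ on $R_i$ by \Cref{degenerate}, with $\eps=\delta$. We claim that after the $i$-th step, $E=O((\delta\rho)^\infty)$ on $\bigcup_{j\leq i}\Int\{\chi_j=1\}$.

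Outside $Y$ this is clear, since $\rho\geq c_*$ there. Before the $i$-th step we have $(1-\chi_i)E=O((\delta\rho)^\infty)$ on the union in question, by induction. Hence $|\kappa|+|\kappa_P|\leq C\rho$ on its intersection with $R_i$, and the claim follows from \eqref{newerror}. In the end,
\begin{equation}\label{rho}
E=O\bigl((\delta\rho)^\infty\bigr)\quad\text{on }\mathcal O .
\end{equation}
All further changes of $f$ will be $O((\delta\rho)^\infty)$, so they preserve \eqref{rho}.

\subsection{Layers}

We divide the remaining critical points into layers, separated by levels on which $dK$ is not too small.

\begin{lemma}\label{sard}
For every large integer $n$ there is a number $c_n$ in the middle third of $(\frac1{n+1},\frac1n)$ such that $|dK|>n^{-6}$ wherever $\bigl||K|-c_n\bigr|\leq n^{-9}$.
\end{lemma}

\begin{proof}
Put $r=n^{-3}$ and cover $W$ by $O(r^{-2})$ coordinate squares of side $r$. If $|dK|\leq r^2$ at two points $z,z'$ of one square, the trapezoid rule gives
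\[
K(z')-K(z)=\tfrac12(dK_z+dK_{z'})(z'-z)+O(r^3)=O(r^3).
\]
So the values of $|K|$ on $\{|dK|\leq r^2\}$ have an $r^3$-neighborhood of measure $O(r)=O(n^{-3})$. For large $n$, this neighborhood cannot cover the middle third.
\end{proof}

Fix a large $n_0$ and put $c_{n_0-1}=\infty$. For $n\geq n_0$ choose $b_n\colon\R\to[0,1]$ with support in $(c_n,c_{n-1})$, equal to $1$ on $[c_n+n^{-9},c_{n-1}-n^{-9}]$, and with $i$-th derivative $O(n^{9i})$. Put
\[
\omega_n^\pm=b_n(\pm K)\,\theta(n^2|dK|^2),\qquad V_n^\pm=\Int\{\omega_n^\pm=1\}.
\]
The functions $\omega_n^\pm$ have disjoint supports in $Y$, and each of their derivatives is bounded by a power of $n$. Moreover,
\begin{equation}\label{layer}
c/n\leq\pm K\leq\rho\leq C/n\quad\text{and}\quad E=O\bigl((\delta/n)^\infty\bigr)\qquad\text{on }\supp\omega_n^\pm .
\end{equation}

Consider a point with $c_n\leq|K|<c_{n-1}$ that is not in $V_n^+\cup V_n^-$. Either $|dK|\geq1/n$ there, or \Cref{sard} applies. In both cases $|dK|\geq n^{-6}$. Hence $\rho\leq C|dK|^{1/6}$ outside the union of all $V_n^\pm$. In view of \eqref{rho}, we obtain \eqref{goal} once $E$ vanishes on all $V_n^\pm$.

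\subsection{Positive layers}

Here we transfer $K$, $E$ and $\omega=\omega_n^+$ to $\Sigma$ by means of $\pi_\delta$. Let $\mathcal K(\varphi)$ be the curvature of $f\circ\pi_\delta^{-1}+\varphi\nu$. On the closed surface $\Sigma$ we solve
\begin{equation}\label{elliptic}
\omega\,(\mathcal K(\varphi)-K)+(1-\omega)(\Delta\varphi-\varphi)=0 .
\end{equation}
At $\varphi=0$ the left-hand side is $\omega E=O((\delta/n)^\infty)$. Let $\mathcal L$ be its linearization there.

The principal part of the linearization of $\mathcal K$ is the cofactor matrix of the second fundamental form, up to a factor in $[c,C]$. On $\supp\omega$ this form is bounded, has a positive direction, and has determinant at least $c/n$ by \eqref{layer}. So $\mathcal L$ is elliptic, with eigenvalues in $[c/n,C]$. Each derivative of its coefficients is bounded by a power of $n/\delta$.

The thinness of the bands provides a barrier. Choose $G\geq0$ with support in $N$ and $G\geq1+DF_{J\bar u}(j^21)$ on $Y$. Let $v$ be given by \Cref{insertion}(b), so that $Jv=r\vartheta^2$ with $r\geq0$. Then $\beta=1-v_\delta$ tends to $1$ uniformly as $\delta\to0$, and
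\[
(\mathcal L\beta)\circ\pi_\delta=\omega\,\bigl(DF_{J\bar u}(j^21)-G\bigr)-(1-\omega)(1+r|\vartheta|^2)+o(1)\leq-\tfrac12,
\]
uniformly in $n$. If $\varphi/\beta$ has a positive maximum $M$, then $\varphi-M\beta$ has maximum $0$, and at that point $\mathcal L\varphi\leq M\mathcal L\beta\leq-M/2$. Applying this to $\pm\varphi$ gives $\|\varphi\|_\infty\leq4\|\mathcal L\varphi\|_\infty$.

Since $\mathcal L\colon C^{i+2,1/2}\to C^{i,1/2}$ has index zero, it is invertible. The norm of its inverse is at most $C_i(n/\delta)^{C_i}$. To see this, apply the interior Schauder estimates \cite[Ch.~6]{gt} on balls whose radius is a high power of $\delta/n$. After rescaling and a linear change of variables with distortion $O(n^{1/2})$, the operator is close to the Laplacian on such a ball.

The quadratic remainder in \eqref{elliptic} also satisfies estimates polynomial in $n/\delta$. So for small $\delta$ and all $n$, the contraction principle gives a solution $\varphi_n\in C^{2,1/2}$, unique in a ball whose radius is a power of $\delta/n$. It is smooth by elliptic regularity. For each $i$, the same argument works in $C^{i+2,1/2}$ for all but finitely many pairs $(\delta,n)$, and yields the same solution. Hence $\varphi_n=O((\delta/n)^\infty)$.

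Add $\sum_n\omega_n^+\cdot(\varphi_n\nu)\circ\pi_\delta$ to $f$. The series converges in $C^\infty(W)$, and its sum is $O((\delta\rho)^\infty)$ by \eqref{layer}. The new error vanishes on every $V_n^+$.

\subsection{Negative layers}

For $n>n_0$ put
\[
K_n=-c_n+(K+c_n)\,\theta\bigl(n^2(K+c_n)/3\bigr)\,\theta\bigl(n^2|dK|^2/2\bigr).
\]
Since $c_{n-1}-c_n\leq3/n^2$, we have $K_n=K$ on $\supp\omega_n^-$. On the support of the second summand, $|K+c_n|\leq6/n^2$ and $|dK|\leq2/n$. Therefore
\[
c/n\leq-K_n\leq C/n,\qquad|dK_n|\leq C/n,\qquad|\partial^\alpha K_n|\leq C_\alpha n^{2|\alpha|}.
\]
Let $K_{n_0}$ be any negative smooth function that equals $K$ on $\supp\omega_{n_0}^-$.

We go through the pairs $(R,\chi)=(R_i,\chi_i)$ once more. In the operator $\mathcal M$ of \Cref{legendre}, keep $A_1,A_2,A_3$, but replace the explicit factor $\kappa$ and the source $H$ by
\[
\kappa_n=K_n+\omega_n^-(1-\chi)E,\qquad H_n=\omega_n^-\chi E .
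\]
This changes nothing on $V_n^-$. By \eqref{layer}, \Cref{hyperbolic} applies with $\eps=\delta/n$, and gives solutions $\Phi_n=O((\delta/n)^\infty)$. Modify $f$ using $\Phi=\sum_n\omega_n^-\Phi_n$, cut off near the top of $R$. This change is smooth and $O((\delta\rho)^\infty)$, and it vanishes where $K>0$. By \eqref{newerror}, it multiplies the error on each $V_n^-$ by $1-\chi$.

Since $\prod_i(1-\chi_i)=0$ on $Y$, the final error vanishes on all $V_n^\pm$. This proves \eqref{goal}.

\subsection{Reparametrization}

Outside $\mathcal O$ we have $|dK|\geq c_*$ and $dE\to0$. Together with \eqref{goal}, this allows us to fix $\delta$ such that $|dE|\leq|dK|/2$ on $W$. For $0\leq t\leq1$ put
\[
\Xi_t=-\frac{E\,\nabla K}{\langle\nabla K,\nabla K+t\nabla E\rangle}\quad\text{on }W\setminus Z,\qquad\Xi_t=0\quad\text{on }Z .
\]
The denominator is at least $|dK|^2/2$. By \eqref{goal}, every derivative of $\Xi_t$ on $W\setminus Z$ is $O(|dK|^m)$ for all $m$, so $\Xi_t$ is smooth on $W$. Since $E=0$ on $Z$, we have $E+d(K+tE)(\Xi_t)=0$ everywhere. The flow $\phi_t$ of $\Xi_t$ thus satisfies $(K+tE)\circ\phi_t=K$. Consequently,
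\[
K_{f\circ\phi_1}=K_f\circ\phi_1=(K+E)\circ\phi_1=K,
\]
and $f\circ\phi_1$ is the required realization.\qed

\section{Applications}\label{applications}

\begin{proof}[Proof of \Cref{main2}]
Extend the given function smoothly to the double of the surface so that it takes both signs. Apply \Cref{main1} and restrict the realization.
\end{proof}

The next statement describes all singular loci of Gauss maps of embeddings, together with the signs of the complementary regions.

\begin{corollary}[Sign patterns]\label{signs}
Let $U_+,U_-$ be disjoint open subsets of a closed connected orientable surface $W$ of genus $g$. The following are equivalent:
\begin{enumerate}[(i)]
\item There is a smooth embedding $f\colon W\to\R^3$ with $U_\pm=\{\pm K_f>0\}$.
\item $U_+\neq\emptyset$ and, if $g\geq1$, also $U_-\neq\emptyset$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose smooth functions $K_\pm\geq0$ that are positive exactly on $U_\pm$, and apply \Cref{main1} to $K_+-K_-$.
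\end{proof}

In particular, every proper closed subset of $S^2$ is the zero set of the curvature of some smooth embedding with non-negative curvature.

\begin{corollary}[Local solvability up to coordinates]\label{local}
Let $K$ be any smooth function near $0\in\R^2$. There are a local diffeomorphism $\phi$ fixing $0$ and a smooth function $U$ near $0$ such that
\[
\det D^2U=(K\circ\phi)\,(1+|\nabla U|^2)^2 .
\]
\end{corollary}

\begin{proof}
Apply \Cref{main2} to a small disc, and write the image as a graph over its tangent plane at the image of $0$.
\end{proof}

\begin{remark}
The recent preprint \cite{oai} constructs a smooth metric that has no smooth local isometric immersion into $\R^3$. By \Cref{local}, no obstruction of this kind can depend on the curvature function alone.
\end{remark}

\begin{remark}
The tubes in the proof of \Cref{model} may follow knotted and linked arcs, and the realization is isotopic to $\Sigma$. We have not treated arbitrary isotopy classes of embeddings, nor immersions of non-orientable surfaces. For the latter there is an additional necessary condition: the set $\{K>0\}$ must be orientable, since the mean curvature vector does not vanish on it.
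\end{remark}

\begin{thebibliography}{99}

\bibitem{dah} B. E. J. Dahlberg, \emph{The converse of the four vertex theorem}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2131--2135.

\bibitem{dgpv} D. DeTurck, H. Gluck, D. Pomerleano and D. S. Vick, \emph{The four vertex theorem and its converse}, Notices Amer. Math. Soc. \textbf{54} (2007), 192--207.

\bibitem{gk} M. Ghomi and M. Kossowski, \emph{$h$-principles for hypersurfaces with prescribed principal curvatures and directions}, Trans. Amer. Math. Soc. \textbf{358} (2006), 4379--4393.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{glu} H. Gluck, \emph{The generalized Minkowski problem in differential geometry in the large}, Ann. of Math. \textbf{96} (1972), 245--276.

\bibitem{glu2} H. Gluck, \emph{Manifolds with preassigned curvature---a survey}, Bull. Amer. Math. Soc. \textbf{81} (1975), 313--329.

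\bibitem{gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{hhl} Q. Han, J.-X. Hong and C.-S. Lin, \emph{Local isometric embedding of surfaces with nonpositive Gaussian curvature}, J. Differential Geom. \textbf{63} (2003), 475--520.

\bibitem{kw1} J. L. Kazdan and F. W. Warner, \emph{Curvature functions for compact $2$-manifolds}, Ann. of Math. \textbf{99} (1974), 14--47.

\bibitem{kw2} J. L. Kazdan and F. W. Warner, \emph{Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures}, Ann. of Math. \textbf{101} (1975), 317--331.

\bibitem{lev} H. I. Levine, \emph{Elimination of cusps}, Topology \textbf{3} (1965), suppl. 2, 263--296.

\bibitem{lin1} C.-S. Lin, \emph{The local isometric embedding in $\R^3$ of $2$-dimensional Riemannian manifolds with nonnegative curvature}, J. Differential Geom. \textbf{21} (1985), 213--230.

\bibitem{lin2} C.-S. Lin, \emph{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math. \textbf{39} (1986), 867--887.

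\bibitem{mmr} C. Mendes de Jesus, S. M. Moraes and M. C. Romero Fuster, \emph{Stable Gauss maps from a global viewpoint}, Bull. Braz. Math. Soc. \textbf{42} (2011), 87--103.

\bibitem{mey} Y. Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M. Bony}, Rend. Circ. Mat. Palermo (2) (1981), suppl. 1, 1--20.

\bibitem{mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{oai} OpenAI, \emph{A smooth metric with no local isometric immersion into three-space}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{pal} R. S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. \textbf{11} (1960), 274--277.

\bibitem{ryc} V. S. Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. \textbf{60} (1999), 237--257.

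\bibitem{ste} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{tay} M. E. Taylor, \emph{Partial differential equations III: Nonlinear equations}, Springer, 1996.

\bibitem{wra} D. J. Wrazidlo, \emph{Singular patterns of generic maps of surfaces with boundary into the plane}, arXiv:1902.03911.

\bibitem{yom} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. \textbf{264} (1983), 495--515.

\end{thebibliography}

\end{document}
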